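\documentclass[11pt]{amsart}
\usepackage[text={440pt,660pt},centering]{geometry}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent- \emph{Step #1: #2.}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stable boundary reactions up to dimension seven]{Stable solutions for boundary reactions:\\ the De Giorgi conjecture up to dimension 8+1}
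\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $d\le7$, the only stable solutions of
\[
(-\Delta)^{1/2}u=u-u^3,\qquad |u|\le1\qquad\text{in }\R^d,
\]
are the constants $\pm1$ and the one-dimensional layers. No energy bound is assumed, and more general double-well potentials are allowed. This was known for $d\le3$, by work of Figalli and Serra. Together with a theorem of Savin, it gives the De Giorgi conjecture for the half-Laplacian in the whole conjectured range $d\le8$, with no assumption on the limits at infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The De Giorgi conjecture}
De Giorgi asked whether a bounded solution of $-\Delta u=u-u^3$ in $\R^d$ with $\partial_{x_d}u>0$ must depend on a single variable when $d\le8$. The threshold comes from minimal surfaces, since stable minimal cones are flat up to dimension seven \cite{Simons}. The answer is positive for $d=2,3$ \cite{GG,AC} and negative for $d\ge9$ \cite{dPKW}. Savin \cite{Sa1} treated $d\le8$ assuming that
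\begin{equation}\label{limits}
\lim_{x_d\to\pm\infty}u=\pm1 .
\end{equation}

\subsection{Monotone vs. stable solutions}
In general the two limits in \eqref{limits} are stable solutions in $\R^{d-1}$, so one is led to classify those. For the Laplacian this was done recently in $\R^3$ \cite{CFFFS,L1} and, under an energy bound, in $\R^4$ \cite{FlS} and up to $\R^7$ \cite{L2}. The preprint \cite{OAI} announces the result in $\R^7$ without an energy bound. We use none of these works.

\subsection{Boundary reactions and the half-Laplacian}
This paper concerns the equation
\begin{equation}\label{eq}
(-\Delta)^{1/2}u+W'(u)=0,\qquad |u|\le1\qquad\text{in }\R^d,
\end{equation}
where $(-\Delta)^{1/2}u(x)={\rm p.v.}\int (u(x)-u(y))|x-y|^{-d-1}dy$. Its solutions are the traces of harmonic functions in $\R^{d+1}_+$ that satisfy a nonlinear Neumann condition. We assume that $W\in C^\infty(\R)$ and
\begin{equation}\label{W}
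\begin{gathered}
W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0>W''(0),\\
sW'(s)<0\quad\text{for }0<|s|<1 .
\end{gathered}
\end{equation}
Examples are the Allen--Cahn potential $\frac14(1-s^2)^2$ and the Peierls--Nabarro potential $1+\cos\pi s$. A solution is \emph{stable} if
\[
\Q(\xi):=\frac12\iint\frac{(\xi(x)-\xi(y))^2}{|x-y|^{d+1}}\,dx\,dy+\int W''(u)\xi^2\,dx\ge0
\]
for all Lipschitz $\xi$ with compact support. By \cite[Theorem 1.2]{CS} there is a unique increasing $\phi$, with $\phi(0)=0$ and $\phi(\pm\infty)=\pm1$, such that $\phi(x_d)$ solves \eqref{eq}. We call the functions $\phi(e\cdot x+b)$, $|e|=1$, \emph{layers}. They are stable.

For the Allen--Cahn potential, the following two statements are Conjecture 1.2 of \cite{FS} and the half-Laplacian case of Conjecture 1.4 there.

\begin{conjecture}\label{c1}
If $d\le8$, every solution of \eqref{eq} with $\partial_{x_d}u>0$ is one-dimensional.
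\end{conjecture}

\begin{conjecture}\label{c2}
If $d\le7$, every stable solution of \eqref{eq} is one-dimensional.
\end{conjecture}

\subsection{Results on the two conjectures}
Both hold for $d=2$ by Cabr\'e and Sol\`a-Morales \cite{CS}, and the first holds for $d=3$ by Cabr\'e and Cinti \cite{CC}. Savin \cite[Theorem 1.3]{Sa2} proved Conjecture \ref{c1} under the additional assumption \eqref{limits}. Figalli and Serra \cite{FS} proved Conjecture \ref{c2} for $d=3$, and hence Conjecture \ref{c1} for $d=4$. To our knowledge, all the remaining cases were open.

The closest result in higher dimensions is due to Dipierro, Serra, Tsiamis, and Valdinoci \cite{DSTV}, building on \cite{CDSV}. They classify stable solutions up to $\R^7$ for $(-\Delta)^s$ with $s<1/2$ close to $1/2$. In that regime blow-downs are nonlocal minimal cones, which is no longer true for $s=1/2$.

\subsection{Results of the paper}
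We prove both conjectures.

\begin{theorem}\label{thm}
Let $d\le7$ and let $W$ satisfy \eqref{W}. Then every stable solution of \eqref{eq} is a layer or one of the constants $\pm1$.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\le8$ and let $W$ satisfy \eqref{W}. Then every solution of \eqref{eq} with $\partial_{x_d}u>0$ is a layer.
\end{corollary}

The three-dimensional theorem of \cite{FS} allows any nonlinearity, while we need \eqref{W}. We expect the dimensions $7$ and $8$ to be optimal, but we do not construct counterexamples.

The starting point is an $\epsilon$-regularity result valid in all dimensions.

\begin{proposition}\label{prop}
Let $d\ge3$ and $k_0\in(0,1/2)$. There are $\epsilon_0,c_*\in(0,1)$ and $R_0$, depending only on $d$, $W$, $k_0$, with the following property. If $u$ is a stable solution of \eqref{eq} with $u(0)=0$, and
\[
\int_{B_R}\big(|\nabla u|-\partial_eu\big)\le\epsilon_0R^{d-1}
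\]
for some $R\ge R_0$ and $|e|=1$, then $\partial_eu>(1-k_0)|\nabla u|$ in $B_{c_*R}$.
\end{proposition}

\subsection{The method and its sources}
At a large scale $R$, most of $\{u=0\}$ consists of smooth sheets that attract each other. Their number is not known to be bounded. Put $n=d-1$ and $L=\log R$, and let $1/\mu$ be the largest radius for which both tangent balls at a point miss the zero set. Up to errors, we prove that
\[
\Delta\log\mu+V\ge\G\ge0\qquad\text{and}\qquad\int V\varphi^2\le\int|\nabla\varphi|^2
\]
on the zero set, with the same potential $V=|A|^2+\mu^2/L$. Here $\G$ is quadratic in $\nabla\log\mu$. If $u$ is not a layer, then $\mu$ decays like $1/|x|$ on average over many scales. Testing with $\varphi^2\approx|x|^{2-n}$ then gives $n-2<(n-2)^2/4$, which fails for $n=6$. In this way curvature and multiplicity are excluded together.

The function $\mu$ and its differential inequality come from the work of Andrews \cite{An} and Brendle \cite{Br} on mean curvature flow. The radial test function is that of Simons \cite{Simons}. The analogous interaction between sheets of nonlocal minimal surfaces was found in \cite{DdPW} and exploited in \cite{CDSV,DSTV}. The $BV$ estimate below refines those of \cite{CSV,FS}. Proposition \ref{prop} is proved by a De Giorgi iteration on the tilt of the normal, an idea used by Bellettini \cite{Be} for minimal hypersurfaces. The barrier in Lemma \ref{ball} follows \cite[Section 3]{Sa2}.

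\subsection{Structure of the paper}
Section \ref{s2} contains the basic estimates, and Section \ref{s3} the proof of Proposition \ref{prop}. Section \ref{s4} describes the zero set. Theorem \ref{thm} and Corollary \ref{cor} are proved in Section \ref{s5}, the only place where the dimension is restricted.

\section{Ingredients of the proofs}\label{s2}

From now on $u$ is a stable solution of \eqref{eq} and $d=n+1\ge3$. Constants depend on $d$, $W$, and parameters already fixed, and $a\simeq b$ means $ca\le b\le Ca$. We write $K(z)=|z|^{-d-1}$, $\Lambda=(-\Delta)^{1/2}$, and $\kappa=|\mathbb S^{n-1}|/n$, so that
\begin{equation}\label{kappa}
\int_{\R^n}K(z,h)\,dz=\frac\kappa{h^2},\qquad\int_{\{1<|z|<t\}\subset\R^n}\frac{z_iz_j}{|z|^{n+2}}\,dz=\kappa\,\delta_{ij}\log t .
\end{equation}
Fix $\theta\in(0,1)$ and $c_0>0$ such that $W''\ge c_0$ in a neighborhood of $\{\theta\le|s|\le1\}$, and set
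\begin{gather*}
\Sigma=\{u=0\},\qquad\T=\{|u|\le\theta\},\qquad\delta=1+\dist(\cdot,\Sigma),\\
p=|\nabla u|,\qquad dm=p\,dx,\qquad\nu=\nabla u/p\quad\text{on }\{p>0\}.
\end{gather*}
In double integrals $K=K(x-y)$, $f=f(x)$, and $f'=f(y)$. A \emph{cutoff of $B_r$} is $\chi_0(\cdot/r)$, where $\chi_0\in C^\infty_c(B_1;[0,1])$ is fixed and equals $1$ on $B_{3/4}$. For such a cutoff $\chi$, integration by parts gives
\begin{equation}\label{tail}
\big|\Lambda\big((1-\chi)\partial^ku\big)\big|\le C_kr^{-1-k}\qquad\text{in }B_{r/2}.
\end{equation}

All derivatives of $u$ are bounded, so stable solutions form a compact family in $C^\infty_{\rm loc}$. The only stable constants are $\pm1$. Thus, if $\T\ne\emptyset$ and $\partial_eu\ge p/2$ everywhere, then $\partial_eu>0$ by the strong maximum principle. If moreover $\partial_eu=p$, then $u$ is a layer, because its limits are stable constants.

We shall twice use the standard absorption lemma \cite[Lemma 6.1]{Gi}: if $Y\ge0$ is bounded and $Y(s)\le\frac12Y(s')+B(s'-s)^{-N}$ for $s_1\le s<s'\le s_2$, then $Y(s_1)\le C_NB(s_2-s_1)^{-N}$.

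\begin{lemma}\label{decay}
{\rm(a)} If $u$ is not constant, then $\Sigma\ne\emptyset$, $1-|u|\le C/\delta$, and $|\nabla^ku|\le C_k\delta^{-1-k}$ for $k\ge1$.

{\rm(b)} If $|a|\le2$, $r\ge1$, and $\partial_au\ge0$ on $\T\cap B_r$, then $\partial_au\ge-Cr^{-2}$ in $B_{cr}$.
\end{lemma}

\begin{proof}
A nonnegative stable solution is identically $1$. Indeed, it is positive, and comparison with small multiples of the first Dirichlet eigenfunction of a large ball gives $\inf u>0$. A limit of translates attains the infimum, so $W'(\inf u)\ge0$ and $\inf u=1$. The same applies to nonpositive solutions. By compactness, $\delta\le C$ on $\T$.

Suppose that $\Lambda v+c\,v\le b$ on $B_r\cap\{v>0\}$, with $b\ge0$ constant, and let $\chi$ be a cutoff of $B_r$. Evaluating at a positive maximum of $v-(1-\chi)\sup v_+$ we find
\[
v(0)\le C\big(b+r^{-1}\sup v_+\big).
\]
Applied to $1\mp u$ in a ball of radius $r\simeq\delta(x)$ that avoids $\T$, this gives the first bound. Next apply it to $\pm\chi\partial^ku$ in smaller balls, using \eqref{tail}, the differentiated equation, and induction on $k$. We get
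\[
\sup_{B_{r/4}(x)}|\partial^ku|\le Cr^{-1-k}+Cr^{-1}\sup_{B_r(x)}|\partial^ku|,
\]
and $k+1$ iterations prove (a). The same argument for $-\chi\partial_au$ proves (b).
\end{proof}

Define
\begin{gather*}
\Gamma(x)=\frac12\int K|\nu-\nu'|^2\,dm(y)=\int K\,\big(p(y)-\nu(x)\cdot\nabla u(y)\big)\,dy,\\
\D(\varphi)=\frac12\iint K(\varphi-\varphi')^2\,dm\,dm .
\end{gather*}
We call $\varphi$ \emph{admissible} if it is bounded and $p\varphi$ is Lipschitz with compact support. Since $\Lambda\nabla u+W''(u)\nabla u=0$, we have $\Lambda p+W''(u)p=-\Gamma$ on $\{p>0\}$. We combine this with the identity
\begin{equation}\label{alg}
(p\varphi-p'\varphi')^2=pp'(\varphi-\varphi')^2+(p-p')(p\varphi^2-p'\varphi'^2).
\end{equation}
For admissible $\varphi$ we obtain
\begin{equation}\label{stab}
0\le\Q(p\varphi)=\D(\varphi)-\int\Gamma\varphi^2\,dm .
\end{equation}
Here and in Section \ref{s3}, such computations are justified by restricting $K$ to $\{|z|>\epsilon\}$ and letting $\epsilon\to0$. Note that $\Gamma\in L^1_{\rm loc}(m)$, because $pp'|\nu-\nu'|^2\le|\nabla u-\nabla u'|^2$.

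\begin{lemma}\label{BV}
For $r\ge2$ and every ball of radius $r$,
\[
m(B_r)\le Cr^n(\log r)^{1/2},\qquad\int_{B_r}\Gamma\,dm\le Cr^{n-2}(\log r)^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $M=\sup_xm(B_r(x))$ and $I=\iint_{B_{2r}\times B_{2r}}K|\nu-\nu'|^2dm\,dm$. If $\varphi$ is a cutoff of $B_{4r}$, then \eqref{stab} can be rearranged as
\[
\iint K|\nu-\nu'|^2\varphi\varphi'\,dm\,dm\le\iint K(\varphi-\varphi')^2\,\nabla u\cdot\nabla u'\,dx\,dy .
\]
On the right, integrate by parts in $y$ over $\{|y-x|>1\}$. The integral in $y$ is at most $Cp(x)r^{-2}\log r$ if $|x|\le8r$, and at most $Cp(x)r^n|x|^{-d-1}$ otherwise. Hence $I\le CMr^{-2}\log r$.

Let $\beta_t$ be a standard mollifier, $t\le r/2$. Then
\[
\big(\beta_t*p-|\nabla\beta_t*u|\big)^2(z)\le\frac12\iint\beta_t(z-x)\beta_t(z-y)|\nu-\nu'|^2dm\,dm,
\]
and $\int\beta_t(z-x)\beta_t(z-y)\,dz\le CtK(x-y)$. Therefore
\begin{equation}\label{moll}
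\int_{B_{3r/2}}\big(\beta_t*p-|\nabla\beta_t*u|\big)\le C(r^dt\,I)^{1/2}.
\end{equation}
As $|\nabla\beta_t*u|\le C/t$ and the center is arbitrary, $M\le Cr^d/t+C(r^{d-2}tM\log r)^{1/2}$. The choice $t=r/(4\sqrt{\log r})$ gives the first bound. The second follows from the bound on $I$ and from $\int_{|y-x|>r}K\,dm(y)\le Cr^{-2}\sqrt{\log r}$.
\end{proof}

The next inequality is of Faber--Krahn type. Its point is the gain of a logarithm.

\begin{lemma}\label{FK}
There is $s_0$ such that, if $s\ge s_0$ and $\varphi\ge0$ is admissible with $m(\{\varphi>0\})\le s^n$, then
\[
\int_\T\varphi^2\,dm\le C\frac{s^2}{\log s}\,\D(\varphi).
\]
\end{lemma}

\begin{proof}
Write $1=\sum\chi_j^2$ on $\mathbb S^n$, with finitely many Lipschitz $\chi_j\ge0$ supported in balls of radius $1/2$. By \eqref{stab}, $\D(\varphi\chi_j(\nu))\le C\D(\varphi)$. So it suffices to bound $a=\int_\T\psi^2dm$ for $\psi=\varphi\chi_j(\nu)$. We set $\psi=0$ where $p=0$, and we may assume that $|\nu-e_d|\le1/2$ on $\{\psi>0\}$.

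Let $T=s^{1/(2N)}$ with $N=N(d)$ large, and call $x\in\T$ \emph{good} if $\Gamma(x)\le T^{-N}$. For such $x$ the nonnegative function $p-\nu(x)\cdot\nabla u$ has integral at most $T^{2d+2-N}\le1/T$ on $B_{T^2}(x)$. By compactness, $u$ is close to a layer with direction $\nu(x)$ around each point of $\T\cap B_{T^2/2}(x)$. Thus $p\ge c$ and $|\nu-\nu(x)|\le1/10$ on that set.

Let $\Pi(x)=(x_1,\dots,x_n,u(x))$. Suppose that $x$ is good, $\psi(x)>0$, and $\Pi(x)=(z,l)$. For $|h|\le T$ and $|l'|\le\theta$, the segment from $(z,l)$ to $(z+h,l')$ lifts uniquely through $\Pi$ to a path from $x$ to a point $x_{h,l'}\in\T$, and $|x_{h,l'}-x|\le C(1+|h|)$. Distinct points of a fiber have distinct endpoints.

On $\R^n\times[-\theta,\theta]$ define $\Psi(z,l)=\sum_{\Pi(x)=(z,l)}\psi(x)^2$. By the area formula, $\int\Psi\simeq a$ and $|\{\Psi>0\}|\le s^n$. Summing over the same fiber,
\[
\Psi(z,l)-\Psi(z+h,l')\le\sum_{x\text{ not good}}\psi(x)^2+2\sum_{x\text{ good}}\psi(x)\,|\psi(x)-\psi(x_{h,l'})| .
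\]
Let $\omega(t)=\fint_{|h|<t}\iiint|\Psi(z,l)-\Psi(z+h,l')|\,dz\,dl\,dl'\,dh$. By symmetry this is twice the integral of the positive part. We use \eqref{stab} for the first sum and the change of variables $(h,l')\mapsto x_{h,l'}$ for the second. For $1\le t\le T$ we get
\[
\omega(t)\le C\sqrt s\,\D(\varphi)+Ct\sqrt{a\D_t},\qquad\D_t:=t^{-n-2}\iint_{|x-y|\le Ct}(\psi-\psi')^2dm\,dm .
\]
The sum of $\D_t$ over dyadic $t$ is at most $C\D(\varphi)$. So $\D_t\le C\D(\varphi)/\log s$ for some $t\in[1,T]$.

The triangle inequality gives $\omega(kt)\le k\omega(t)$ for $k\in\mathbb N$. The bound on $|\{\Psi>0\}|$ gives $\omega(kt)\ge ca$ once $kt\ge Cs$. Hence $a\le Cs^{3/2}\D(\varphi)+Cs\,(a\D(\varphi)/\log s)^{1/2}$, which proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{s3}

Let $L=\log R$, let $\chi$ be a cutoff of $B_R$, and let $b=C_1R^{-2}$ with $C_1$ large. Fix $x_0\in B_{R/4}$. In Steps 1--3 all balls are centered at $x_0$. For $0\le j\le J:=\lfloor\frac14\log_8R\rfloor$ put
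\begin{gather*}
r_j=8^{-j}R/4,\qquad\gamma_j=1-\tfrac{k_0}4(1-2^{-j}),\\
h_j=\big(\chi\,(\gamma_jp-\partial_eu)-b\big)_+,\qquad E_j=r_j^{-n}\int_{B_{r_j}}h_j .
\end{gather*}
We show by induction that $E_j\le\epsilon\,\Theta^{-j}$, where $\Theta=8^{4(n+2)}$ and $\epsilon=4^n\epsilon_0$. This holds for $j=0$. Assume it up to some $j<J$, and write $r=r_j$ and $h=h_j\one_{B_r}$.

\step{1}{a subsolution}
Let $x\in B_{r/2}$ with $h(x)>0$. By induction and the hypothesis of the proposition,
\[
\int_{\R^d\setminus B_r}Kh_j(y)\,dy\le CR^{-2}+C\sum_{i<j}r_i^{-2}E_i\le CR^{-2}.
\]
Write $\gamma_jp-\partial_eu=\gamma_j(p-\nu(x)\cdot\nabla u)+\partial_au$, with $a=\gamma_j\nu(x)-e$. Using \eqref{tail}, at $x$ we find
\[
\Lambda h+W''(u)(h+b)\le-\tfrac12\Gamma_\chi+CR^{-2},\qquad\Gamma_\chi(x):=\int K\chi(y)\big(p(y)-\nu(x)\cdot\nabla u(y)\big)dy,
\]
with $C$ independent of $C_1$. For $C_1$ large, this gives
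\begin{equation}\label{sub}
\Lambda h+W''(u)h\le-\tfrac12\Gamma_\chi+Cb\,\one_\T\qquad\text{on }B_{r/2}\cap\{h>0\}.
\end{equation}
The same holds for $\hat h=h_{j+1}\one_{B_r}$. By Lemma \ref{BV}, $\Gamma\le\Gamma_\chi+CR^{-2}\sqrt L$.

\step{2}{a Caccioppoli inequality}
Let $r/4\le s<s'\le r/2$ and $\ell=s'-s$. Take $\eta$ equal to $1$ on $B_s$ and supported in $B_{s+\ell/2}$, with $0\le\eta\le1$ and $|\nabla\eta|\le C/\ell$. Multiplying \eqref{sub} by $h\eta^2$ and using \eqref{alg},
\[
\Q(h\eta)+\frac12\int\Gamma h\eta^2\le CLr^{-2}\int h+\frac12\iint K(\eta-\eta')^2hh' .
\]
In the last term we use $h'\le2p'$. By Lemma \ref{BV}, the pairs with $|x-y|\ge\ell/L$ contribute at most $C\ell^{-2}\sqrt L\log L\int h$. For the other pairs $x\in B_{s'}$, and with $t=\ell/L$,
\[
\int_{B_t(x)}\frac{dm(y)}{|x-y|^n}\le t^2\Gamma(x)+\Big|\int_{B_t(x)}\frac{\nabla u(y)}{|x-y|^n}\,dy\Big|\le t^2\Gamma(x)+CL,
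\]
after an integration by parts on $\{|y-x|>1\}$. Thus
\[
\Q(h\eta)+\frac12\int\Gamma h\eta^2\le\frac C{L^2}\int_{B_{s'}}\Gamma h+\frac{CL}{\ell^2}\int h .
\]
Since $\Q\ge0$, the absorption lemma gives $\int_{B_{3r/8}}\Gamma h\le CLr^{-2}\int h$. Now take $s=r/4$, $s'=3r/8$, and $\varphi=h\eta/p$. As $h\le2p$, \eqref{stab} yields
\begin{equation}\label{cacc}
\D(\varphi)\le\Q(h\eta)+2\int\Gamma h\eta^2\le CLr^{n-2}E_j .
\end{equation}

\step{3}{the iteration}
Let $\tau=(\gamma_j-\gamma_{j+1})/2\simeq2^{-j}$. We apply Lemma \ref{FK} to $(\varphi-\tau)_+$ with $s=\max\{s_0,r(E_j/\tau)^{1/n}\}\le r$. Note that $s^2/\log s\le Csr/L$, and that $\varphi\ge2\tau$ on $B_{r/4}\cap\{\hat h>0\}$. By \eqref{cacc},
\[
m\big(\T\cap B_{r/4}\cap\{\hat h>0\}\big)\le C\tau^{-2}sr^{n-1}E_j .
\]
On $\{\hat h>0\}$ we have $\hat h+b\le2p$. So \eqref{sub} gives $\Lambda\hat h+c_0\hat h\le Cp\,\one_{\T\cap\{\hat h>0\}}$ in $B_{r/2}$, in the sense of distributions. Testing with a cutoff of $B_{r/4}$, we conclude that
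\[
E_{j+1}\le C8^j\big(E_j^{1/n}+r_j^{-1}\big)E_j\le C\big(\epsilon^{1/n}+R^{-1/2}\big)E_j .
\]
For $\epsilon_0$ small and $R_0$ large, this closes the induction.

\step{4}{conclusion}
We have shown that $\int_{B_1(x_0)}h_J\le CR^{-2}$ for every $x_0\in B_{R/4}$. Since $h_J$ is uniformly Lipschitz, $\partial_eu\ge(1-k_0/4)p-o(1)$ in $B_{R/4}$ as $R\to\infty$. By compactness, $p\ge c$ on $\T\cap B_{R/5}$. Hence, for $a=e-(1-k_0)\tilde e$ with $|\tilde e|=1$, we have $\partial_au\ge c$ on $\T\cap B_{R/5}$. Lifting segments from the origin as in Lemma \ref{FK}, we also get $|\T\cap B_t|\ge ct^n$ for $C\le t\le R/5$.

Let $\tilde\chi$ be a cutoff of $B_{cR}$. By Lemma \ref{decay}(b) and \eqref{tail}, the function $v=\tilde\chi\partial_au+CR^{-2}$ satisfies $v\ge R^{-2}$ in $\R^d$ and $\Lambda v+C'v\ge0$ in $B_{cR/2}$. Touch $v$ from below with a multiple of a cutoff of $B_1(x)$, and evaluate this inequality at the contact point. For $|x|\le c_*R$ we obtain
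\[
v(x)\ge c\int\frac{v(y)\,dy}{(1+|x-y|)^{d+1}}\ge c\,(c_*R)^{-2}.
\]
If $c_*$ is small, then $\partial_au>0$ in $B_{c_*R}$ for every $\tilde e$, as claimed.\qed

\section{The geometry of the zero set}\label{s4}

Define the regularity scale
\[
\rho(x)=\sup\big\{r\ge0:\ \partial_eu>(1-k_0)p\ \text{ in }B_r(x)\text{ for some }|e|=1\big\},
\]
where $k_0$ is fixed in the next lemma. The function $\rho$ is $1$-Lipschitz or identically infinite. Let $\sigma$ be the $n$-dimensional Hausdorff measure on $\Sigma$. Given a unit normal $N$, which is $\nu$ unless otherwise stated, we write $A=-dN$ and $H=\operatorname{tr}A$. We fix $\alpha=10^{-3}$. The constant $\rho_0$ will be increased finitely many times.

\subsection{Curvature estimates}

\begin{lemma}\label{reg}
There are $k_0$ and $\rho_0$ with the following property. Let $0\in\Sigma$, $\nu(0)=e_d$, and $\rho_0\le\rho\le\rho(0)$, with $\rho$ finite. For $(z,\xi)\in\R^n\times\R$ with $|z|,|\xi|\le c\rho$, define $U(\xi)=u(0,\xi)$, and define $G$ by $u(z,G(z,\xi))=U(\xi)$. Then $U'\simeq(1+|\xi|)^{-2}$, $|\nabla G-e_d|\le1/10$, and
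\begin{equation}\label{Gest}
|\nabla_z^jG(z,0)|\le C\rho^{1-j},\qquad|\nabla_z^j\partial_\xi G|\le C\rho^{\alpha-j}\qquad(1\le j\le22).
\end{equation}
In particular, if $\rho(0)=\infty$ then $u$ is a layer.
\end{lemma}

\begin{proof}
Fix an even integer $k>4n+132/\alpha$, and let $\epsilon>0$ be small depending on $k$.

\step{1}{first derivatives}
We claim that $u_d/\phi'(\phi^{-1}(u))\to1$ uniformly in $B_{c\rho}$ as $k_0,c,1/\rho\to0$. Along points with $\delta$ bounded this holds because $u$ converges to a layer. If $\delta\to\infty$, rescale by $\delta$ around the nearest zero. By Lemma \ref{decay} the rescalings converge to $\sgn x_d$, smoothly away from $\{x_d=0\}$. Since $\Lambda\sgn x_d=2\kappa/x_d$, the equation and its derivative give $\delta|W'(u)|\to2\kappa$ and $\delta^2W''(u)u_d\to2\kappa$. The same holds for $\phi$, and the claim follows.

We may therefore assume that $u_d\simeq\delta^{-2}$ and $|\nabla G-e_d|\le\epsilon$. Rescale lengths by a factor $\varepsilon\simeq1/\rho$, so that $G$ is defined on $\cC_1$, where $\cC_s=(-s,s)^d$. Put $L=\log(1/\varepsilon)$. For $X=(z,\xi)$ put $P(X)=(z,G(X))$ and $d\pi=dz\,dU(\xi)$. The map $P$ carries $\pi$ to $u_d\,dx$. By Lemma \ref{decay} and implicit differentiation,
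\begin{equation}\label{crude}
U'\simeq\frac{\varepsilon}{(\varepsilon+|\xi|)^2},\qquad|\nabla^jG|\le C_j(\varepsilon+|\xi|)^{1-j},\qquad\int_{\cC_1}\frac{d\pi(Y)}{|X-Y|^n}\le CL .
\end{equation}

\step{2}{an energy estimate}
Set
\[
V(s)=\int_{\cC_s}|\nabla_z^kG|^2d\pi,\qquad J(s)=\frac1L\iint_{\cC_s\times\cC_s}\frac{|\nabla^k_zG(X)-\nabla_z^kG(Y)|^2}{|X-Y|^{n+2}}\,d\pi\,d\pi .
\]
Let $1/4\le s<s'\le1/2$ and $a=(s'-s)/10$. For $i\le n$ we have $u_d\Lambda u_i=u_i\Lambda u_d$ and $u_i=-G_iu_d$, so
\[
{\rm p.v.}\int K(P(X)-y)\big(G_i(X)u_d(y)+u_i(y)\big)dy=0 .
\]
Write $Z=X-Y$, $q=(G(X)-G(Y)-Z_d)/|Z|$, and $F(q)=K(Z/|Z|+qe_d)$. Then $|q|\le\epsilon$ and $F(q)\simeq1$. We regard $q$ as a function of $z$, with $Z$ and $\xi$ fixed. If $\chi$ is an even cutoff of $B_a$, the equation becomes
\begin{equation}\label{hod}
{\rm p.v.}\int\frac{\chi(Z)}{|Z|^d}F(q)\,\partial_iq\;d\pi(Y)=b_i(X,G)+b_0(X,G)\,G_i\qquad\text{in }\cC_{s'} .
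\end{equation}
The derivatives of $b_0$ and $b_i$ up to order $k$ are bounded by $Ca^{-C}$. For the integrals outside $P(\cC_1)$, this follows from the divergence theorem and $|u|\le1$.

Apply $k-1$ derivatives in $z$. Then $F(q)\partial_iq$ becomes $F(q)\partial^kq+\mathcal E$. Each term of $\mathcal E$ is a bounded function times a product of at least two derivatives of $q$, of total order $k$. On a cube in $z$, the Gagliardo--Nirenberg inequalities give
\[
\|\mathcal E\|_{L^2}\le C\epsilon\big(1+\|\nabla_z^kq\|_{L^2}\big).
\]
They also bound the differentiated right-hand side in $L^2$ by $Ca^{-C}(1+\|\nabla^k_zG\|_{L^2})$.

Let $f=\partial^kG$, and let $\eta$ equal $1$ on $\cC_s$ and vanish outside $\cC_{s+a}$, with $|\nabla\eta|\le C/a$. Multiply by $\eta^2f$ and integrate in $d\pi(X)$. The integrand in \eqref{hod} and its derivatives are antisymmetric in $(X,Y)$, and
\[
(\eta^2f)(X)-(\eta^2f)(Y)=|Z|\big(\eta^2(X)\,\partial^kq+O(|f(Y)|/a)\big).
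\]
Using \eqref{crude} and Young's inequality, we obtain
\begin{equation}\label{JV}
J(s)\le C\epsilon J(s+3a)+C_\epsilon a^{-C}\big(1+V(s+3a)\big),
\end{equation}
where the first constant does not depend on $\epsilon$.

\step{3}{interpolation}
We claim that, for small $t$,
\begin{equation}\label{VJ}
V(s)\le Ct^2J(s+4t)+Ct^{-C}.
\end{equation}
Let $t_0=\varepsilon^{1/(2k)}$. If $t\le t_0\sqrt L$, the claim follows from \eqref{crude}. Otherwise, write $J=J(s+4t)$. By \eqref{crude}, the region $|\xi|\ge t_0$ contributes at most $C$ to $V(s)$. Let $\bar f(z)$ be the $dU$-average of $f(z,\cdot)$ over $|\xi|\le\varepsilon$. Jensen's inequality gives
\begin{gather*}
\int_{\cC_s\cap\{|\xi|\le t_0\}}\fint_{|h|<t_0}|f(z,\xi)-\bar f(z+h)|^2\,dh\,d\pi\le Ct_0^2LJ\le Ct^2J,\\
\iint\frac{|\bar f(z)-\bar f(z')|^2}{(\varepsilon+|z-z'|)^{n+2}}\,dz\,dz'\le CLJ .
\end{gather*}
There are at least $cL$ dyadic scales in $[\varepsilon,t_0]$. So for one of them, say $t_1$, we have $\fint_{|h|<t_1}\|\bar f(\cdot+h)-\bar f\|_{L^2}^2\le Ct_1^2J$. By the triangle inequality the same holds with $t$ in place of $t_1$, on the cube of half-side $s+t$. Finally $|\beta_t*\bar f|\le Ct^{-k}$, because $\bar f$ is a $k$-th derivative of a bounded function. This proves \eqref{VJ}.

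Insert \eqref{VJ} in \eqref{JV}, with $t$ a small multiple of a large power of $a$. The absorption lemma gives $J(1/3)\le C$, and hence $V(1/4)\le C$.

\step{4}{pointwise bounds}
By Step 3 and \eqref{crude}, the norms of $\nabla_z^kG$ and $\partial_\xi^4G$ in $L^2(\cC_{1/4},dX)$ are at most $C\varepsilon^{-3}$. Since $k>4n$, the function $|\omega|^{k/2}|\tau|/(1+|\omega|^k+\tau^4)$ is in $L^2(\R^n\times\R)$. Cutting off and taking Fourier transforms, we get $|\nabla_z^{k/2}\partial_\xi G|\le C\varepsilon^{-3}$ in $\cC_{1/5}$. Interpolation with $|\partial_\xi G|\le2$ gives $|\nabla^j_z\partial_\xi G|\le C\varepsilon^{-6j/k}\le C\varepsilon^{-\alpha}$ for $j\le22$.

Also, $V(1/4)\le C$ provides $|\xi_0|\le\varepsilon$ with $\|G(\cdot,\xi_0)\|_{H^k}\le C$. Therefore $\|G(\cdot,0)\|_{C^{22}}\le C$. Scaling back we obtain \eqref{Gest}. If $\rho(0)=\infty$, letting $\rho\to\infty$ gives $\nabla_zG\equiv0$.
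\end{proof}

\begin{lemma}\label{mean}
In the setting of Lemma \ref{reg}, for $\rho^{3/4}\le t\le c\rho$,
\begin{equation}\label{Hform}
\Big|\kappa H(0)\log t-\int_{|y|>t}K(y)u(y)\,dy\Big|\le C|A(0)|+\frac{Ct}{\rho^2}.
\end{equation}
Consequently, at every point of $\Sigma$ with $\rho_0\le\rho<\infty$,
\begin{equation}\label{Hest}
|H|\le\frac C{\rho\log\rho},\qquad\rho^2|\nabla H|+\rho^3|\nabla^2H|\le\frac C{(\log\rho)^{9/10}} .
\end{equation}
\end{lemma}

\begin{proof}
Write $A=A(0)$ and $H=H(0)$. Extend $U$ from $[-c\rho,c\rho]$ to $\R$ so that $U-\sgn=O(|\xi|^{-1})$ and $U^{(j)}=O(|\xi|^{-1-j})$. Regard it as a function of $x_d$. Then $|\Lambda U|\le C/(1+|\xi|)$. Moreover $\int_\R U'\Lambda U=0$, because $\Lambda U$ is a multiple of the Hilbert transform of $U'$. Multiplying \eqref{eq} at $(0,\xi)$ by $U'$ and integrating, we find
\begin{equation}\label{bal}
\begin{gathered}
\int_{|\xi|<t/8}I(\xi)\,dU(\xi)=O(t^{-2}),\\
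I(\xi):={\rm p.v.}\iint K(z,s-\xi)\big(U(s)-u(z,s)\big)\,dz\,ds .
\end{gathered}
\end{equation}
We split $I(\xi)$ into three parts.

The complement of the cylinder $\{|z|<t,\ |s|<t\}$ contributes
\[
-\int_{|y|>t}Ku+O\big(|A|+t\rho^{-2}+(|\xi|+\log t)t^{-2}\big).
\]
Here we used Lemma \ref{decay}, the oddness of $\sgn s$, and $|G(z,0)|\le|A||z|^2+C|z|^3\rho^{-2}$.

On $\{|z|\le1,\ |s|<t\}$, differentiating $u_i=-G_iu_d$ and using \eqref{Gest} gives $|\nabla_z^2u|\le C|A|+C\rho^{2\alpha-2}$. By symmetry in $z$, this part contributes $O(|A|+\rho^{2\alpha-2})$.

On the rest of the cylinder we use the layer-cake formula. The levels $U(\zeta)$ with $|\zeta|\ge t/2$ contribute $O(t^{-2})$. The others contribute $\int_{|\zeta|<t/2}j(\xi,\zeta)\,dU(\zeta)$, where
\[
j(\xi,\zeta)=\int_{1<|z|<t}\int_0^{G(z,\zeta)-\zeta}K(z,\zeta-\xi+s)\,ds\,dz .
\]
By Lemma \ref{reg}, $|G(z,\zeta)-\zeta|\le|z|/10$ and
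\[
G(z,\zeta)-\zeta=a_\zeta\cdot z+\tfrac12Az\cdot z+O\big(|z|^3\rho^{-2}+|\zeta||z|^2\rho^{\alpha-2}\big),\qquad|a_\zeta|\le C|\zeta|\rho^{\alpha-1}.
\]
Freeze the kernel at $s=0$, with error $O(|s|(|z|+|\zeta-\xi|)^{-n-3})$. The term $a_\zeta\cdot z$ cancels by symmetry, and \eqref{kappa} gives
\[
j=\frac\kappa2H\log t+O\Big(|A|\log(2+|\zeta-\xi|)+\frac t{\rho^2}+|\zeta|\rho^{\alpha-2}\log t+\frac{\zeta^2\rho^{2\alpha-2}}{1+|\zeta-\xi|}\Big).
\]
Both measures $dU$ have mass $2+O(1/t)$ and density at most $C(1+|\cdot|)^{-2}$. Since $t\rho^{-2}\ge\rho^{-5/4}$, inserting the three parts in \eqref{bal} proves \eqref{Hform}.

The choice $t=c\rho$ gives the first bound in \eqref{Hest}. The second follows by interpolation with $|\nabla^{20}H|\le C\rho^{-21}$.
\end{proof}

\subsection{The size of the irregular set}
Let $\Sigma_t=\{x\in\Sigma:\rho(x)\ge t\}$ and $\Sigma_*=\Sigma_{\rho_0}$. By Lemmas \ref{reg} and \ref{BV}, $\sigma(\Sigma_*\cap B_r)\le Cr^n\sqrt{\log r}$ for $r\ge2$.

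Let $L$ be large and let $E\subset\Sigma$ be a set on which $\log\rho\ge L/4$. The \emph{tube} over $E$ is $\{x+s\nu(x):x\in E,\ |s|\le L^5\}$. By Lemmas \ref{decay} and \ref{reg}, as $L\to\infty$,
\begin{equation}\label{tube}
\begin{gathered}
\nu(x+s\nu(x))=\nu(x)+o(1)\ \text{ in the tube, and}\\
\text{the projection of the tube onto $E$ carries $m$ to $(2+o(1))\sigma$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{size}
Let $r$ be large and $\frac12\log r\le L\le2\log r$.

{\rm(a)} For $\rho_0\le t\le r$, the set $\Sigma\cap B_r\cap\{\rho\le2t\}$ is covered by $CL^{3/2}(r/t)^{n-2}$ balls of radius $t$.

{\rm(b)} Suppose that $\omega,\tilde\omega\ge0$ and that $\omega(x)\le\tilde\omega(y)$ whenever $x\in\Sigma_*$ and $|y-x|\le4\rho(x)/c_*$. Then $\int_{\Sigma_*}\omega\rho^{-2}d\sigma\le C\int\tilde\omega\,\Gamma\,dm$. Moreover, $\int_{\Sigma_*\cap B_r}\rho^{-2}d\sigma\le Cr^{n-2}L^{3/2}$.

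{\rm(c)} If $t\simeq rL^{-3}$ and $\mathcal U$ is the tube over $\Sigma_t$, then $m(B_r\setminus\mathcal U)\le Cr^nL^{-4}$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ with $\rho(x)\le2t$, and let $B=B_{3t/c_*}(x)$. Proposition \ref{prop} gives $m(B)-|\int_B\nabla u|\ge ct^n$. Hence
\[
t^{-n-2}\iint_{B\times B}|\nu-\nu'|^2dm\,dm=2t^{-n-2}\Big(m(B)^2-\Big|\int_B\nabla u\Big|^2\Big)\ge ct^{n-2}.
\]
Summing over a maximal $t$-separated set and using Lemma \ref{BV} gives (a).

The area of $\Sigma_t$ in a ball of radius $t$ is at most $Ct^n$. So the same summation gives
\[
\int_{\Sigma_t\setminus\Sigma_{2t}}\omega\rho^{-2}d\sigma\le Ct^{-n-2}\iint_{|x-y|\le Ct}\tilde\omega\,|\nu-\nu'|^2dm\,dm .
\]
The sum over $t=2^j\rho_0$ proves the first part of (b). The second follows from Lemma \ref{BV}, since the points with $\rho\ge r$ contribute at most $Cr^{n-2}$.

For (c) we use $p\le C\delta^{-2}$. The points at distance at least $t/L$ from $\Sigma$ have mass at most $Cr^{n-1}L^8$. Among the others, those whose nearest zero is not in $\Sigma_t$ have mass at most $CL^2t^2r^{n-2}$, by (a) and Lemma \ref{BV}. Integrating along normal lines, the remaining points outside $\mathcal U$ have mass at most $CL^{-5}\sigma(\Sigma_t\cap B_{2r})$.
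\end{proof}

\subsection{Tangent balls}

\begin{lemma}\label{ball}
Suppose that an open ball of large radius $r$ is disjoint from $\Sigma$ and has $y\in\Sigma$ on its boundary. Then, with $L=\log r$ and $N$ pointing into the ball,
\[
\rho(y)\ge\frac{cr}{L^4},\qquad H(y)\ge-\frac{C\log L}{rL}.
\]
\end{lemma}

\begin{proof}
Assume that $u>0$ in the ball, the other case being symmetric. After halving $r$ and translating, the ball is $B_{2r}(-y)$ and $|y|=r$. Let $v_a=\phi(a-|x|)-\epsilon$, where $\epsilon=C_2L/r$ and $r/2\le a\le r+1$. By Lemma \ref{decay}, $v_a<u$ where $||x|-a|\ge r/4$, and everywhere if $a=r/2$. Since $v_{r+1}(y)>u(y)$, some $v_a$ touches $u$ from below, at a point $x_*$ with $|x_*|\simeq r$.

Compare $\phi(a-|x|)$ with the layer $\phi(a-x\cdot x_*/|x_*|)$. The arguments differ by at most $C|x-x_*|^2/r$. So for $t\le cr$ the two functions differ by at most $Ct^{n+2}\min\{t,1\}/r$ in $L^1(B_t(x_*))$. Summing over dyadic $t$, we get $|\Lambda v_a+W'(v_a+\epsilon)|\le CL/r$ at $x_*$. Therefore
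\[
0\le\int K(x_*-x)(u-v_a)\,dx\le W'(u(x_*))-W'(u(x_*)+\epsilon)+CL/r .
\]
For $C_2$ large this forces $x_*\in\T$. Then $x_*$ is within bounded distance of both $\Sigma$ and $\partial B_a$. It follows that $|a-r|\le C$ and $|x_*-y|\le C\sqrt r$.

The last integral is at most $CL/r$. With $s=r/L^4$ and $e=-y/r$, this gives
\[
\int_{B_{2s}(y)}|u-\sgn(e\cdot(x-y))|\le Cs^dL^{-3}.
\]
By \eqref{moll} with $t=s/L^2$ and Lemma \ref{BV},
\[
\int_{B_s(y)}(p-\partial_eu)\le C\big(s^dt\,s^{n-2}L^{3/2}\big)^{1/2}+Cs^dL^{-3}/t\le Cs^nL^{-1/4}.
\]
Proposition \ref{prop} now gives the first claim.

Next apply \eqref{Hform} at $y$ with $\rho=cr/L^4$ and $t=r/L^8$. We have $u\ge1-C/\delta$ in the ball and $u\ge-1$ outside it, so
\[
\kappa H(y)\log t\ge-Cr^{-1}\log L-C|A(y)| .
\]
The principal curvatures are at most $1/r$, so $|A(y)|\le C/r+CH(y)_-$. The second claim follows.
\end{proof}

For the rest of this section we assume that $\rho$ is finite. For $x\in\Sigma_*$ define
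\[
\mu(x)=\sup_{y\in\Sigma\setminus\{x\}}\frac{2|(y-x)\cdot\nu(x)|}{|y-x|^2},\qquad w=\log\mu .
\]
The two open tangent balls of radius $1/\mu(x)$ are disjoint from $\Sigma$, and the principal curvatures satisfy $|\lambda_i|\le\mu$. Derivatives of functions on $\Sigma_*$ are intrinsic.

\begin{lemma}\label{harnack}
On $\Sigma_*$ we have $\mu\simeq1/\rho$ and $|\nabla w|\le C\mu$, and $w$ is locally semiconvex.
\end{lemma}

\begin{proof}
Rescale so that $x=0$, $\nu(0)=e_d$, and $\rho(0)=1$. For $|y|\ge c$, the quotients defining $\mu$, without the absolute value, are bounded in $C^2$ as functions of $x$ near $0$. By \eqref{Gest} the same holds for $|y|\le c$, if we keep fixed the difference between the graph coordinates of $y$ and $x$. So $\mu$ is semiconvex and $\mu+|\nabla\mu|\le C$. It remains to prove that $\mu(0)\ge c$.

Otherwise there is a sequence of solutions with $\mu(0)\to0$, for which the logarithm $L$ of the unscaled value of $\rho(0)$ tends to infinity. Then $\Sigma$ lies locally in thinner and thinner neighborhoods of $\{x_d=0\}$, and $u\to\sgn x_d$ away from that hyperplane. Let $\chi=\min\{1,(L^3\rho-1)_+\}$. For each fixed $S$, Lemma \ref{size} and \eqref{Hest} give
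\begin{equation}\label{var}
\int_{B_S}|\nabla\chi|\,d\sigma\to0,\qquad\int_{B_S}\chi|H|\,d\sigma\le C_SL^{-1/4}\Big(\int_{B_S}\chi\,d\sigma\Big)^{1/2}\le C_S .
\end{equation}

Let $F(z)=e^{-a|z|^2}$ on $\R^n$. Choose $a$ so large that $\Delta F>0$ outside a small ball over which $\Sigma$ is a single graph. If $2b\ge\|D^2F\|_\infty$, the trace of $D^2(F+bx_d^2)$ on any hyperplane is at least $\Delta F$. Thus $f=(F+bx_d^2-e^{-aS^2})_+$ satisfies $\Delta_\Sigma f^2\ge2f(\Delta F-C_S|H|)$ on $\Sigma_*\cap B_{2S}$, and it vanishes on $\Sigma$ near $\partial B_{2S}$. Integrating against $\chi$ gives $\int_{B_{S/2}}\chi\,d\sigma\le C_S$.

By \eqref{var}, the first variations of the varifolds $\chi\sigma$ now tend to zero. Any limit is stationary and supported in $\{x_d=0\}$, so it has constant multiplicity by the constancy theorem \cite[Theorem 41.1]{Si}. The multiplicity is one near the origin, hence everywhere. By \eqref{tube} and Lemma \ref{size}(c), $m(B_S)$ tends to twice the area of the equatorial disc. So does $\int_{B_S}u_d$, by the divergence theorem. Proposition \ref{prop} gives $\rho(0)\ge c_*S$, a contradiction for $S$ large.
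\end{proof}

If the supremum defining $\mu(x)$ is attained, we choose, measurably in $x$, a point $y=y(x)$ that attains it. We call $y$ the \emph{partner} of $x$. One of the two tangent balls at $x$ touches $\Sigma$ at $y$, which is a smooth point by Lemma \ref{ball}. We orient $\Sigma$ at $x$ and $y$ by the normals $N$ and $N_y$ pointing into this ball. If there is no partner, we choose $N$ so that $\lambda_1=\mu$.

\begin{lemma}\label{twopoint}
In the sense of distributions on the interior of $\Sigma_*$,
\begin{equation}\label{main}
\Delta w+|A|^2+\cR\ge\G:=\sum_{\lambda_i<\mu}\frac{\mu+\lambda_i}{\mu-\lambda_i}\,w_i^2\ge0,
\end{equation}
where $w_i$ are the derivatives in the principal directions and $\cR\le C\mu^2(\log\rho)^{-9/10}$. At points with a partner, writing $D=y-x$,
\begin{equation}\label{R}
\cR=-\mu H-\frac{2\big(H(y)-H-\nabla H\cdot D\big)}{\mu|D|^2},\qquad\mu_i=\frac{2(\mu-\lambda_i)D_i}{|D|^2}\quad\text{a.e.}
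\end{equation}
\end{lemma}

\begin{proof}
The computation is that of \cite{An,Br}. By semiconvexity it suffices to argue at points where $\mu$ is twice differentiable.

Suppose that $x$ has a partner. The function $Z=\frac12\mu(x)|y-x|^2-(y-x)\cdot N(x)$ is nonnegative and vanishes at $(x,y)$. The condition $\nabla_xZ=0$ is the second formula in \eqref{R}. Use the principal frame $e_i$ at $x$ and its reflection $e_i-2D_iD/|D|^2$ at $y$. From $D\cdot N=\mu|D|^2/2$, $N_y=N-\mu D$, and the Codazzi equations we get
\begin{gather*}
\Delta_xZ=\tfrac12|D|^2\big(\Delta\mu+|A|^2\mu-H\mu^2\big)-2\nabla\mu\cdot D+\nabla H\cdot D+n\mu-H,\\
\Delta_yZ=n\mu-H(y),\qquad\partial_{x_i}\partial_{y_i}Z=-(\mu-\lambda_i).
\end{gather*}
The inequality $\sum_i(\partial_{x_i}+\partial_{y_i})^2Z\ge0$ therefore reads
\begin{equation}\label{mu}
\Delta\mu+(|A|^2+\cR)\mu\ge\sum_{\lambda_i<\mu}\frac{2\mu_i^2}{\mu-\lambda_i}.
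\end{equation}
Since $\mu_i=0$ when $\lambda_i=\mu$, this is \eqref{main}. The bound on $\cR$ follows from \eqref{Hest} and Taylor's formula if $|D|\le c\rho$, and from \eqref{Hest} and Lemma \ref{ball} if $|D|\ge c\rho$.

Suppose now that there is no partner. The tangent ball misses $\Sigma$, so the symmetric cubic form $\nabla A$ vanishes on the eigenspace of $\lambda_1=\mu$. Any tangent field $V$ with $V(x)=e_1$ satisfies $\mu\ge A(V,V)/|V|^2$, with equality at $x$. Hence $\mu_i=\nabla_iA_{11}$, and this vanishes when $\lambda_i=\mu$. Choose $\nabla_1V=\sum_{\lambda_i<\mu}\mu_ie_i/(\mu-\lambda_i)$ and $\nabla_jV=0$ for $j\ne1$ at $x$. Comparing Laplacians and using Simons' identity $\Delta A_{11}=\nabla_{11}H+H\mu^2-|A|^2\mu$, we obtain \eqref{mu} with $\cR=-\mu H-\nabla_{11}H/\mu$. Again \eqref{Hest} bounds $\cR$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s5}

Adding or removing a variable on which $u$ does not depend preserves \eqref{eq} and stability, up to multiplying $W$ by a positive constant. So we may assume that $n=6$. Suppose that $u$ is neither constant nor a layer. We may assume that $0\in\Sigma$, and $\rho(0)<\infty$ by Lemma \ref{reg}. In this section constants may depend on $u$, and $o(1)$ refers to $R\to\infty$.

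Let $r=\max\{|x|,1\}$ and $L=\log R$. Since $\rho\le Cr$, the function $v=\log(\mu r)$ is bounded below on $\Sigma_*$. Define
\begin{gather*}
\varphi^2=r^{2-n}e^{-|\log(r/R)|/\sqrt L},\qquad\psi=\varphi^2e^{-v/\sqrt L}\le(1+o(1))\varphi^2,\\
\Omega=\big\{x\in\Sigma_*:|\log(r/R)|+v<L^{2/3}\big\},\qquad\av F=\int_\Omega F\psi\,d\sigma,\\
\M=\av{r^{-2}},\qquad\K=\av{r^{-2}+|A|^2+|\nabla w|^2}.
\end{gather*}
On $\Omega$, both $\log r$ and $\log\rho$ equal $(1+o(1))L$. Summing Lemma \ref{size}(b) over dyadic annuli shows that $\int_{\Sigma_*\setminus\Omega}\psi\mu^2d\sigma$ decays faster than any power of $L$. For the same reason we may integrate by parts on $\Omega$ with errors $o(1)$: it suffices to replace $\psi$ by $(\psi-e^{-L^{1/6}}r^{2-n})_+$, which vanishes outside $\Omega$.

\step{1}{the cost of the test function}
We claim that $\M\ge c$ and
\begin{equation}\label{upper}
\int\Gamma\varphi^2dm\le\D(\varphi)\le2\kappa L\Big(\frac{(n-2)^2}4+o(1)\Big)\M .
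\end{equation}
The first inequality follows from \eqref{stab}, after a cutoff at infinity justified by Lemma \ref{BV}.

Let $\mathcal U$ be the tube over the set $\{x\in\Sigma:|\log(r/R)|\le\frac12L^{2/3},\ \rho\ge rL^{-3}\}$. This set lies in $\Omega$, and on it $\psi=(1+o(1))\varphi^2$. By \eqref{tube} and Lemmas \ref{BV} and \ref{size}(c),
\begin{equation}\label{mass}
\int_{\mathcal U}\frac{\varphi^2}{r^2}\,dm\le(2+o(1))\M,\qquad\int_{\R^d\setminus\mathcal U}\frac{\varphi^2}{r^2}(\log2r)^{3/2}\,dm=o(1).
\end{equation}
Proposition \ref{prop} gives $m(B_R)\ge cR^n$, while $m(B_{R/L})=o(R^n)$. Hence $\M\ge c$.

The pairs with $|x-y|\ge r(x)/2$ also satisfy $|x-y|\ge r(y)/3$. They contribute at most $C\int\varphi^2r^{-2}\sqrt{\log2r}\,dm=o(L\M)$ to $\D(\varphi)$. For the other pairs,
\[
K(\varphi-\varphi')^2\le C\varphi^2r^{-2}|x-y|^{-n}.
\]
By Lemma \ref{BV} and \eqref{mass}, those with $x\notin\mathcal U$ contribute $o(1)$. Those with $x\in\mathcal U$ and $|x-y|\notin[L^{10},rL^{-4}]$ involve only $O(\log L)$ dyadic scales, and contribute $o(L\M)$.

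For the remaining pairs, write $y=(z,G(z,\xi))$ in the coordinates of Lemma \ref{reg} at the zero nearest to $x$. Here $dm\le C\,dz\,dU$, so the levels $|\xi|\ge L^5$ contribute $o(L\M)$. On the other levels $y-x=(z,o(|z|))$ and $dm=(1+o(1))\,dz\,dU$. Moreover
\[
|\varphi-\varphi'|\le\frac{n-2}2\,\frac\varphi r\,\Big(\Big|\frac xr\cdot(y-x)\Big|+o(|z|)\Big).
\]
Now \eqref{kappa} and \eqref{mass} give \eqref{upper}.

By Lemma \ref{size}(b) with $\omega=\varphi^2$ and $\tilde\omega=C\varphi^2$, we deduce
\begin{equation}\label{mu2}
\int_{\Sigma_*}\varphi^2\mu^2\,d\sigma\le CL\M .
\end{equation}

\step{2}{almost parallel sheets}
Let $\cP$ be the set of $x\in\Omega$ at which $\mu$ is twice differentiable and
\[
|A|+|\nabla w|+1/r\le L^{-1/4}\mu .
\]
Let $x\in\cP$. By \eqref{Gest}, the quotient defining $\mu(x)$ is at most $\mu(x)/2$ for $|y-x|\le c\rho$. So $x$ has a partner, and every maximizer has $|D|\ge c\rho$. By \eqref{R} the tangential part of $D$ is $O(L^{-1/4}/\mu)$, and hence $\mu D=2N+o(1)$. Using \eqref{Hest},
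\begin{equation}\label{Rpar}
\cR=-\tfrac12\mu H(x)-\big(\tfrac12+o(1)\big)\mu H(y)+o(\mu^2/L)\qquad\text{on }\cP .
\end{equation}

A point $y$ is the partner of at most one $x\in\cP$ from each side. Indeed, the ball must be the largest tangent ball on that side of $y$ that misses $\Sigma$. Two such points $x$ would then be maximizers for each other at distance $o(\rho)$, which we have excluded.

Differentiating the relation $x+tN=y+tN_y$ at $t=1/\mu(x)$ gives
\[
(I-tA(x))\,dx-(I-tA(y))\,dy=(N_y-N)\,dt .
\]
By the implicit function theorem, this relation locally determines $(x,t)$ as a smooth function of $y$. The projection along $N_y-N$ is an isometry between the two tangent spaces. So the Jacobian of $y\mapsto x$ is
\[
\frac{\det(I-tA(y))}{\det(I-tA(x))}\le(1+o(1))\Big(1-\frac{tH(y)}n\Big)^n\le1+o(1),
\]
by $I-tA(y)\ge0$ and Lemma \ref{ball}. Countably many such local maps cover all pairs. Thus, for $E\subset\cP$ and $F\ge0$, the area formula gives
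\begin{equation}\label{area}
\int_EF(y(x))\,d\sigma(x)\le(1+o(1))\int_{\Sigma_*}F(y)\,\#\{x\in E:y(x)=y\}\,d\sigma(y).
\end{equation}

Let $S=\log L$, and let $\F$ be the set of $x\in\cP$ such that
\[
\sigma\Big(\Big\{\bar x\in\Sigma_*\setminus\cP:\ |\bar x-x|\le\frac S{\mu(x)},\ \ \frac12\le\frac{\mu(\bar x)}{\mu(x)}\le2\Big\}\Big)\le\frac1{S\mu(x)^n}.
\]
For pairs $x,\bar x$ as in this formula we have $\psi(\bar x)\simeq\psi(x)$. For fixed $\bar x$, the corresponding points $x$ have area at most $CS^d\mu(\bar x)^{-n}$. By Fubini's theorem and the definition of $\cP$,
\begin{equation}\label{notflat}
\av{\mu^2\one_{\Omega\setminus\F}}\le CS^{d+1}\int_{\Sigma_*\setminus\cP}\psi\mu^2\,d\sigma\le CS^{d+1}L^{1/2}\K .
\end{equation}

Consider any points $x\in\F$ as $R\to\infty$. Normalize so that $x=0$, $\mu(x)=1$, and $\nu(x)=e_d$. In a ball of fixed small radius, $A$ and $\nabla\mu$ are bounded and tend to zero in measure. So in that ball $\mu\to1$ uniformly and the sheet becomes flat. Since $\rho\simeq1/\mu$, we can repeat this in balls of the same radius along the sheet. We conclude:
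\begin{itemize}
\item[$(*)$] On compact sets, the sheet through $x$ converges in $C^2$ to $\{x_d=0\}$. On this sheet $\mu\to1$, and the complement of $\cP$ has area $o(1)$. Consequently, compact subsets of $\{0<|x_d|<2\}$ eventually miss $\Sigma$, and $u\to\sgn x_d$ there.
\end{itemize}

\step{3}{the gain from stability}
We claim that, for $x\in\Omega$ and $|s|\le L^5$,
\begin{equation}\label{gain}
\Gamma(x+s\nu(x))\ge(1-4\alpha)\kappa L|A|^2+\kappa\mu^2\one_\F-o(\mu^2).
\end{equation}
In the coordinates of Lemma \ref{reg} at $x$, consider first the points $y=(z,G(z,\xi))$ with $\rho^{2\alpha}\le|z|\le\rho^{1-\alpha}$ and $|\xi|\le L^5$. By \eqref{Gest},
\[
|\nu(y)-\nu(x+s\nu(x))|=|Az|+O(L^5\rho^{-1-\alpha}|z|).
\]
By \eqref{kappa}, these points give the first term of \eqref{gain}, up to $o(\mu^2)$.

Let now $x\in\F$, normalized as in $(*)$. On compact sets, the partner of a point of the sheet that lies in $\cP$ and has horizontal coordinate $z$ is $(z,\pm2)+o(1)$. At that partner $\nu=-e_d+o(1)$, because $u$ has constant sign in the tangent ball. The partner map is injective on this part of the sheet, by Step 2. Hence, by \eqref{area}, \eqref{tube}, and Lemma \ref{ball}, the tube over the partners contributes at least
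\[
\frac12\cdot4\cdot2\int_{\R^n}K(z,2)\,dz-o(1)=\kappa-o(1)
\]
to $\Gamma/\mu^2$. This tube is disjoint from the points used before, so \eqref{gain} follows.

Integrate \eqref{gain} against $\varphi^2dm$ on the tube over $\Omega$. By \eqref{upper} and \eqref{mu2}, and since $(n-2)^2/4=4$, for large $R$ we have
\begin{equation}\label{S}
\av{|A|^2}+L^{-1}\av{\mu^2\one_\F}\le4.05\,\M .
\end{equation}

\step{4}{the error term}
Fix a large constant $M$. We bound $\av\cR$ on three sets.

On $\Omega\setminus\F$, Lemma \ref{twopoint} and \eqref{notflat} bound the contribution by $o(\K)$.

On the part of $\F$ where $\mu(y)\ge M\mu(x)$, \eqref{Rpar} and \eqref{Hest} give $\cR\le C\mu(y)^2/(ML)$. Also $\psi(x)\le C\varphi^2(y)$. By \eqref{area} and \eqref{mu2}, the contribution is at most $C\M/M$.

On the rest of $\F$ we claim that $\cR\le(1+o(1))\mu^2/L$. Normalize as in $(*)$ and suppose that $y\to2e_d$, the other case being symmetric. Since $\rho(y)\ge c/M$, the sheet through $y$ subconverges near $y$ to a minimal graph. This graph lies in $\{x_d\ge2\}$ and touches $\{x_d=2\}$, so $A(y)\to0$. Also $A(x)\to0$.

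Apply \eqref{Hform} at $x$ and at $y$, with $t$ small and fixed in the normalized variables. We have $u\to1$ in $\{0<x_d<2\}$ and $u\ge-1$ elsewhere. So in both cases the integral is at least
\[
-2\int_{\{x_d>2\}}K-o(1)=-\kappa-o(1).
\]
Letting $R\to\infty$ and then $t\to0$, we find that $H(x)$ and $H(y)$ are both at least $-(1+o(1))\mu/L$. The claim follows from \eqref{Rpar}.

Choosing $M$ large and using \eqref{S}, we obtain
\begin{equation}\label{total}
\av{|A|^2+\cR}\le4.1\,\M+o(\K).
\end{equation}

\step{5}{the average decay of $\mu$}
Let $a=x\cdot\nu/r$, so that $|\nabla r|^2=1-a^2$ on $\Omega$. We have
\begin{equation}\label{dpsi}
\nabla\log\psi=(2-n)\frac{\nabla r}r+O\Big(\frac{r^{-1}+|\nabla w|}{\sqrt L}\Big),\qquad\operatorname{div}(r^{1-n}\nabla r)=r^{-n}(na^2+raH),
\end{equation}
with $H$ taken with respect to $\nu$. Integrating by parts, for $F=1$ and $F=v$,
\[
\av{r^{-1}\nabla r\cdot\nabla F}=-\av{F\,(na^2r^{-2}+Er^{-1})}+o(1),
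\]
where $|E|\le|H|+CL^{-1/2}(r^{-1}+|\nabla w|)$. By \eqref{Hest} and \eqref{mu2}, $\av{E^2}\le C\K/L$. So the choice $F=1$ gives
\begin{equation}\label{cone}
\av{a^2r^{-2}}\le CL^{-1/2}\K .
\end{equation}
Since $v^2\le C\log^2L+\mu^2r^2/L$, \eqref{mu2} also gives $\av{v^2r^{-2}}\le C\M\log^2L$. The choice $F=v$ and the Cauchy--Schwarz inequality now yield $\av{r^{-1}\nabla r\cdot\nabla v}=o(\K)$. As $w=v-\log r$, this means that
\begin{equation}\label{drift}
\av{r^{-1}\nabla r\cdot\nabla w}=-\M+o(\K).
\end{equation}

\step{6}{conclusion}
Test \eqref{main} with $\psi$. By \eqref{dpsi}, \eqref{drift}, and \eqref{total}, and since $n-2=4$,
\[
\av\G\le\av{|A|^2+\cR}-(n-2)\M+o(\K)\le0.1\,\M+o(\K).
\]
Where $|A|\le\mu/2$ we have $|\nabla w|^2\le3\G$, and elsewhere $|\nabla w|\le C\mu\le C|A|$. With \eqref{S}, this gives $\K\le C\M+o(\K)$. Hence $\K\le C\M$ and
\begin{equation}\label{Gsmall}
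\av\G\le(0.1+o(1))\M .
\end{equation}

Let $f=x\cdot\nu=ar$. Then $|\nabla f|=r|A\nabla r|\le C\mu r$ and $|\Delta f|\le C\mu^2r$. Also $|\nabla\log(\psi\mu^{-2}r^{-4})|\le C\mu$. Integrating by parts and using \eqref{cone},
\[
\av{\mu^{-2}r^{-2}|A\nabla r|^2}=\av{\mu^{-2}r^{-4}|\nabla f|^2}\le C\av{|a|r^{-2}}+o(1)=o(\M).
\]
Let $X$ be the projection of $\nabla r$ onto the principal directions with $|\lambda_i|\le\mu/2$. Then $|\nabla r-X|\le2|A\nabla r|/\mu$ and $|X\cdot\nabla w|^2\le3\G$. By \eqref{drift},
\[
(1-o(1))\M\le\av{r^{-1}|X\cdot\nabla w|}\le\big(3\M\av\G\big)^{1/2}.
\]
Thus $\av\G\ge(\frac13-o(1))\M$, contradicting \eqref{Gsmall}. This proves Theorem \ref{thm}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $d=8$. The solution $u$ is stable, because $\partial_{x_d}u$ is a positive solution of the linearized equation. So $u^\pm=\lim_{x_d\to\pm\infty}u$ are stable solutions in $\R^7$. By Theorem \ref{thm}, each is a layer or a constant $\pm1$. If both are constant, then \eqref{limits} holds, and $u$ is a layer by \cite[Theorem 1.3]{Sa2}.

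Otherwise, since $u^-<u<u^+$, the set $\Sigma$ lies in a half-space. Say $0\in\Sigma\subset\{e\cdot x\le h\}$. Move the ball $B_r(se)$ by decreasing $s$ from $r+h$ until it touches $\Sigma$ at a point $y$. Then $s\ge r$, so $|y|^2\le2(r+h)h$. By Lemma \ref{ball},
\[
\rho(0)\ge\frac{cr}{\log^4r}-|y|\longrightarrow\infty\qquad\text{as }r\to\infty .
\]
Hence $u$ is a layer, by Lemma \ref{reg}.
\end{proof}

\end{document}
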